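\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\reg}{\mathrm{reg}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title[Cancellation for affine surfaces]{Intertwiners and the cancellation problem for affine surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the locally factorial complex affine surfaces $X$ for which $X\times\A^n\cong X'\times\A^n$ always implies $X\cong X'$. They are the surfaces whose smooth locus has nonnegative logarithmic Kodaira dimension, the line bundles over affine curves, the symmetric squares of once-punctured elliptic curves, and the icosahedral surface $x^2+y^3+z^5=0$. For smooth surfaces this settles a conjecture of Dubouloz: the symmetric squares are counterexamples, and there are no others. We construct isomorphisms between cylinders from matrices of determinant one with poles on a prescribed divisor. For singular surfaces these come from the intertwiner that Knibbeler introduced for automorphic Lie algebras.
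\end{abstract}

\maketitle

\section{Introduction}

An affine variety $X$ is called cancellative if, for every $n$, it is determined up to isomorphism by its cylinder $X\times\A^n$. The question of which varieties have this property is named after Zariski. All affine curves have it, by the work of Abhyankar, Eakin and Heinzer from 1972 \cite{AEH}. In 1977, Iitaka and Fujita proved it for varieties of nonnegative logarithmic Kodaira dimension $\bar\kappa$ \cite{IF}. The affine plane was treated soon afterwards by Fujita, Miyanishi and Sugie \cite{Fu,MS}. Affine $4$-space, by contrast, is not cancellative according to a recent preprint \cite{OAI}.

Surfaces that are not cancellative were found by Danielewski in 1989 \cite{Dan}, and Fieseler placed them in a general theory \cite{Fi}. These surfaces are fibred by affine lines over an affine curve. Flenner, Kaliman and Zaidenberg completed the study of such fibrations \cite{FKZ}. They showed in particular that a smooth surface of this kind is cancellative only if it is a line bundle.

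The remaining surfaces with $\bar\kappa=-\infty$ have no action of the additive group. A single variable can therefore be cancelled, by results of Bandman and Makar-Limanov \cite{BML}. Dubouloz discovered that two variables need not cancel \cite{Du2}, building on \cite{Du1}. His examples are complements of cuspidal hyperplane sections of cubic surfaces, and they are fibred by affine lines over $\PP^1$. In the introduction of \cite{Du2} he conjectured that every smooth affine surface with $\bar\kappa=-\infty$ is a line bundle over a curve or fails to cancel $\A^2$. He also conjectured that, in the presence of an additive group action, failure for $\A^2$ implies failure for $\A^1$. The second statement follows from \cite{FKZ}. To our knowledge the first has remained open for fibrations over complete curves.

In this paper we classify the cancellative surfaces among all locally factorial affine surfaces (Theorem \ref{thm:main}). Dubouloz's conjecture turns out to have exactly one family of exceptions, the symmetric squares of once-punctured elliptic curves. The singular part of the classification produces surfaces that are not cancellative although they contain no open set of the form $Z\times\A^1$. We know of no earlier normal surfaces with these two properties.

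Our starting point is a construction from a different subject. For a finite subgroup of $\SL_2(\C)$ and an invariant form $P$, Knibbeler \cite{Kn} builds an equivariant matrix of determinant one out of the position vector and the gradient of $P$. Its poles lie on $P=0$, and he uses it to untwist automorphic Lie algebras. We use matrices of determinant one with prescribed poles to untwist cylinders. For smooth surfaces no symmetry is involved, and the method becomes a form of the argument of Danielewski and Dubouloz. For singular surfaces we need Knibbeler's matrix itself, for the icosahedral group. We let the invariant form vary, and take its coefficients as coordinates on the cylinder.

Section \ref{sec:surfaces} states the classification and describes the surfaces involved. In Section \ref{sec:cylinders} we construct isomorphisms between cylinders. In Section \ref{sec:classification} we show that the surfaces related in this way are not all isomorphic, which proves the theorem. Examples follow in Section \ref{sec:examples} and open questions in Section \ref{sec:discussion}.

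\section{Surfaces of negative logarithmic Kodaira dimension}
\label{sec:surfaces}

\subsection{Cancellative surfaces}
We work over $\C$. A surface is locally factorial if all its local rings are unique factorisation domains. Let $V=\C^2$ and let $\Gamma\subset\SL(V)$ be the binary icosahedral group. The quotient $V/\Gamma$ is the factorial surface $x^2+y^3+z^5=0$. Our main result is the following.

\begin{Theorem}
\label{thm:main}
A locally factorial affine surface $X$ is cancellative if and only if one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $\bar\kappa(X_\reg)\ge0$.
\item $X$ is the total space of a line bundle over a smooth affine curve.
\item $X\cong\mathrm{Sym}^2(E\setminus\{o\})$ for an elliptic curve $(E,o)$.
\item $X\cong V/\Gamma$.
\end{enumerate}
In every other case there is an affine surface $X'\not\cong X$ such that $X\times\A^N\cong X'\times\A^N$, with $N=2$ if $X$ is smooth and $N=4$ if $X$ is singular.
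\end{Theorem}

An $\A^1$-fibration is a morphism onto a smooth curve with general fibre $\A^1$. We use the following results for a normal affine surface $X$.
\begin{enumerate}[label=(\Alph*)]
\item\label{IF} If $\bar\kappa(X_\reg)\ge0$, then $X$ is cancellative. This is \cite{IF}, applied to the smooth loci.
\item\label{MT} If $\bar\kappa(X_\reg)=-\infty$, then $X$ has an $\A^1$-fibration, or $X$ has an open subset isomorphic to the complement of a finite set in $V/G$. Here $G\subset\GL(V)$ is a nontrivial finite group without reflections. This is the theorem of Miyanishi and Tsunoda \cite{MT,Mi2}, applied to $X_\reg$, which contains no complete curve.
\item\label{Mi} Every fibre of an $\A^1$-fibration of $X$, with its reduced structure, is a disjoint union of affine lines \cite{Mi1}.
\item\label{FKZ} Let $X$ be smooth with an $\A^1$-fibration over an affine curve. If $X$ is a line bundle over a curve, then it is cancellative. Otherwise $X\times\A^1\cong X'\times\A^1$ for some $X'\not\cong X$ \cite{FKZ}.
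\end{enumerate}

\subsection{Completions}
A completion $(S,B)$ of $X$ is a projective surface $S\supset X$ that is smooth along $B=S\setminus X$, where $B$ has simple normal crossings. The curve $B$ is connected and is the support of an effective ample divisor \cite{Go}.

A blow-up is \emph{inner} if its centre is a node of $B$, and \emph{outer} if its centre is a smooth point of $B$. We use the same words for the inverse contractions. A prime divisor is inner for $(S,B)$ if it belongs to the boundary after finitely many inner blow-ups. For smooth $S$, the number
\[d(S,B)=K_S\cdot(K_S+B)\]
is unchanged by an inner blow-up and drops by one under an outer blow-up.

A \emph{tip} is a component that meets at most one other component. A \emph{twig} is a chain of rational components that starts at a tip, and in which each member meets at most two other components of $B$. The completion is \emph{admissible} if all curves in twigs have self-intersection at most $-2$. The next two lemmas are of a well-known kind, compare \cite{PZ}.

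\begin{Lemma}
\label{lem:countable}
Let $(S,B)$ and $(S',B')$ be completions of $X$, the second one admissible. Then $S\dashrightarrow S'$ becomes a morphism after inner blow-ups of $S$. In particular, $X$ has at most countably many admissible completions.
\end{Lemma}
\begin{proof}
Take a shortest sequence of blow-ups $\tilde S\to S$ that resolves the map. No $(-1)$-curve is contracted both in $S$ and in $S'$. Suppose that an outer blow-up occurs, and consider the last one. The curves of $\tilde S$ over its centre form a twig containing a $(-1)$-curve. The image of that curve in $S'$ lies in a twig and has self-intersection at least $-1$, a contradiction.

Each admissible completion thus arises from one of the countably many inner blow-ups of $S$ by contracting boundary curves.
\end{proof}

\begin{Lemma}
\label{lem:zero}
Let $S$ be smooth and rational, and suppose that a twig of $B$ contains a curve of nonnegative self-intersection. Then $X$ has an $\A^1$-fibration over an affine curve. If $B$ is reducible, this fibration can be chosen so that its section at infinity is inner for $(S,B)$.
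\end{Lemma}
\begin{proof}
We make the curve a $0$-curve by inner blow-ups, preceded by one outer blow-up if $B$ is irreducible. If a $0$-curve has two neighbours, we can blow up one of its nodes and contract its strict transform. This changes the self-intersections of the neighbours by $1$ and $-1$. Repeating the operation, we turn the neighbour on the side of the tip into a $0$-curve.

After finitely many steps the tip is a $0$-curve. It is then a fibre of a $\PP^1$-fibration, its neighbour is a section, and the rest of the boundary is vertical.
\end{proof}

\subsection{Ruled and icosahedral surfaces}
\label{sec:types}
Let $\pi:X\to C$ be an $\A^1$-fibration of a smooth affine surface over a complete curve of genus $g$. We call such an $X$ \emph{ruled}. A fibre is degenerate if it is reducible or nonreduced, and $\delta$ denotes the number of degenerate fibres.

Extend $\pi$ to a $\PP^1$-fibration of a completion, and contract vertical $(-1)$-curves of the boundary as long as possible. We call the result $(S,B)$ \emph{relatively minimal}. The boundary consists of a section $H$ and of vertical curves of self-intersection at most $-2$.

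We recall some facts on singular fibres of $\PP^1$-fibrations \cite{Mi2}. Such a fibre is a tree, and it can be contracted onto any component of multiplicity one. If it contains only one $(-1)$-curve, then that curve is multiple. We call the component meeting $H$ the \emph{root}. Since $B$ is connected and meets every curve, the root of a singular fibre lies in $B$, and the components outside $B$ are tips of the fibre. It follows that the singular fibres correspond exactly to the degenerate fibres of $\pi$.

Contracting them onto their roots gives a morphism
\begin{equation}
\label{eq:presentation}
(S,B)\longrightarrow(S_0,B_0).
\end{equation}
Here $S_0$ is a $\PP^1$-bundle and $B_0$ is the union of $H$ and $\delta$ fibres. The morphism has the following properties.
\begin{itemize}
\item[$(*)$] It is a composition of inner and outer blow-ups of $(S_0,B_0)$. The strict transform of $B_0$ lies in $B$. The total transform is $\tilde B=B+\sum\bar D_i$, where the $\bar D_i$ are tips of $\tilde B$, and every contracted $(-1)$-curve is one of the $\bar D_i$.
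\end{itemize}
We put $D_i=\bar D_i\cap X$. These are disjoint affine lines.

Singular surfaces have a similar presentation. Let $\bar U=\PP(V\oplus\C)/\Gamma$, and let $L$ be its curve at infinity. There are three singular points on $L$, of types $\frac1\nu(1,1)$ with $\nu=2,3,5$. Resolving them gives a completion $(S_0,B_0)$ of $V/\Gamma$ with
\begin{equation}
\label{eq:fork}
B_0=L+L_2+L_3+L_5,\qquad L^2=-1,\quad L_\nu^2=-\nu,\quad L\cdot L_\nu=1.
\end{equation}
A \emph{ray} is the image in $V/\Gamma$ of a line through the origin. Since an affine surface contains no complete curve, rays are closed in every affine surface that contains $V/\Gamma$ as an open subset.

\begin{Lemma}
\label{lem:icosahedral}
Let $X$ be locally factorial and singular, with $\bar\kappa(X_\reg)=-\infty$. Then $X$ has no $\A^1$-fibration, and it contains $V/\Gamma$ as an open subset. Moreover, $X$ is smooth outside $V/\Gamma$, and it has an admissible completion with a morphism \eqref{eq:presentation} to the pair \eqref{eq:fork} satisfying $(*)$.
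\end{Lemma}
\begin{proof}
A surface is smooth along any smooth Cartier divisor. By \ref{Mi}, an $\A^1$-fibration would therefore make $X$ smooth. So the second case of \ref{MT} holds. The inclusion extends by normality to $V/G\to X$, which is an open immersion by Zariski's main theorem. The class group of $V/G$ at its vertex is $\mathrm{Hom}(G,\C^*)$. Hence $G$ is perfect, and so is conjugate to $\Gamma$.

Because rays are closed in $X$, the divisor $L$ has no centre on $X$. Consequently $X\dashrightarrow\bar U$ is a morphism, and it contracts the components $D_i$ of $X\setminus(V/\Gamma)$. Extend it to a morphism $f$ on a normal projective surface. The singularities of $\bar U$ are rational, so $R^1f_*\OO=0$. This gives $H^1(\OO_{\bar D_i})=0$. Thus $D_i$ is smooth, and $X$ is smooth along it.

There is now a completion $(S,B)$ with a morphism to $S_0$, and we choose it so that no $(-1)$-curve of $B$ is contracted. The total transform $\tilde B$ is a tree. Its subtree $B$ contains $L$ and meets every $\bar D_i$, so the $\bar D_i$ are tips. No $L_\nu$ is among the $\bar D_i$, since otherwise the ray ending on $L_\nu$ would have complete closure in $X$. This proves $(*)$. Finally, $L$ has three neighbours in $B$, and the other components of $B$ have self-intersection at most $-2$.
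\end{proof}

We call the surfaces of Lemma \ref{lem:icosahedral} \emph{icosahedral}.

\section{Isomorphic cylinders from intertwiners}
\label{sec:cylinders}

\subsection{Matrices with prescribed poles}
Let $X$ be a normal affine surface. Let $U\subset X$ be an open set whose complement is a disjoint union of affine lines $D_i$ in the smooth locus. Put
\[\RR_N=\C[y,\tau_1,\dots,\tau_N][[x]],\qquad \KK_N=\RR_N[x^{-1}],\]
and write $\RR=\RR_0$ and $\KK=\KK_0$. The completion of $\OO(X)$ along $D_i$ is isomorphic to $\RR$, because $D_i$ is a smooth affine line with trivial normal bundle. A choice of isomorphism gives a \emph{chart} $\rho_i:\OO(U)\to\KK$. We have $\OO(X)=\bigcap\rho_i^{-1}(\RR)$. Since $X$ is affine, the image of $\OO(U)$ is $x$-adically dense in $\prod_i\KK$.

\begin{Lemma}
\label{lem:frame}
For each $i$, let $b_i\in\KK^N$ and let $M_i\in\SL_N(\KK)$ be a product of elementary matrices. Extend $\rho_i$ to
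\[\iota_i:\OO(U)[t_1,\dots,t_N]\to\KK_N,\qquad t\mapsto b_i+M_i\tau.\]
Then $\bigcap\iota_i^{-1}(\RR_N)$ is a polynomial ring in $N$ variables over $\OO(X)$.
\end{Lemma}
\begin{proof}
After inserting trivial factors, we may assume that the $M_i$ are products of elementary matrices in the same positions. Approximating the entries of these factors gives $M\in\SL_N(\OO(U))$ with $\rho_i(M)^{-1}M_i\in\SL_N(\RR)$ for all $i$. Next choose $b\in\OO(U)^N$ with $\rho_i(M)^{-1}(b_i-\rho_i(b))\in\RR^N$ for all $i$.

The entries of $t'=M^{-1}(t-b)$ are variables of $\OO(U)[t]$, and each $\iota_i$ sends them to variables of $\RR[\tau]$. A polynomial in $t'$ is therefore mapped into $\RR_N$ by all $\iota_i$ exactly when its coefficients lie in $\OO(X)$.
\end{proof}

By Whitehead's lemma, the hypothesis on $M_i$ holds for every product of diagonal and unitriangular matrices that has determinant one.

\subsection{Cylinders over ruled surfaces}
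\label{sec:ruled}
Let $\pi:X\to C$ be ruled, and choose an affine open set $Z\subset C$ with $U=\pi^{-1}(Z)\cong Z\times\A^1$. Let $z$ be the coordinate on $\A^1$. In this subsection the $D_i$ are all the components of $X\setminus U$. Let $s$ be a local parameter at $p_i=\pi(D_i)$.

Units of $\RR$ have roots of every order, so we can choose the chart with $s=x^{e_i}$. The form $ds\wedge dz$ has no zeros or poles near $D_i$ other than $D_i$ itself. Hence $\partial z/\partial y$ is $x^{k_i}$ times a unit of $\RR$. After a change of $y$, the chart takes the familiar Puiseux form
\begin{equation}
\label{eq:ruledchart}
s=x^{e_i},\qquad z=\phi_i(x)+x^{k_i}y,\qquad \phi_i\in\C[x,x^{-1}].
\end{equation}
The order of $ds\wedge dz$ along $D_i$ is $e_i+k_i-1$.

\begin{Proposition}
\label{prop:ruled}
Let $X$ and $X'$ be ruled over $C$ and contain the same $U=Z\times\A^1$. Suppose that the components of their complements can be matched so that $p_i$, $e_i$ and $k_i$ agree. Then $X\times\A^2\cong X'\times\A^2$.
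\end{Proposition}
\begin{proof}
Define $\iota_i:\OO(Z)[z,z',u]\to\C[y,y',\eta]((x))$ by
\[s=x^{e_i},\qquad z=\phi_i+x^{k_i}y,\qquad z'=\phi_i'+x^{k_i}y',\qquad u=x^{-k_i}\eta.\]
Apply Lemma \ref{lem:frame} with $t=(z',u)$ and $M_i=\mathrm{diag}(x^{k_i},x^{-k_i})$. It shows that the functions without a pole under any $\iota_i$ form a polynomial ring in two variables over $\OO(X)$. By symmetry they also form such a ring over $\OO(X')$.
\end{proof}

This is Danielewski's fibre product in coordinates. The variable $u$ plays the role of the inverse line bundle in the argument of Dubouloz \cite{Du2}.

\subsection{The icosahedral intertwiner}
Write $[v,w]$ for the determinant of $v,w\in V$. For an invariant form $F$, put
\[F^\sharp=\frac1{\deg F}\begin{pmatrix}-\partial_2F\\ \partial_1F\end{pmatrix}.\]
This vector is $\Gamma$-equivariant, and $[v,F^\sharp]=F$ by Euler's identity. The intertwiner of \cite{Kn} is the matrix of determinant one with columns $-F^\sharp/F$ and $v$.

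Let $P$ and $Q$ be the invariant forms of degrees $12$ and $20$. They have no common zero apart from the origin. We let $F$ vary by setting
\[w=t_0v+t_1P^\sharp+t_2Q^\sharp,\qquad h=[v,w]=t_1P+t_2Q,\]
where $\Gamma$ acts trivially on $t=(t_0,t_1,t_2)$.

\begin{Lemma}
\label{lem:intertwiner}
There is an invariant $u$ such that $(v,w,u)$ defines an isomorphism
\[\{(v,t)\in V\times\A^3: h\ne0\}\cong\GL_2(\C)\times\A^1.\]
Moreover, $u-t_2/P(v)$ is a regular function of $(v,w)$ on the set $hP(v)\neq0$.
\end{Lemma}
\begin{proof}
On $\GL_2(\C)=\{[v,w]\ne0\}$ the functions $P(v)$ and $Q(v)$ have no common zero. By the Nullstellensatz and averaging, there are invariant functions $\alpha,\beta$ of $(v,w)$ with $\alpha P+\beta Q=1$. Put $u=\alpha t_2-\beta t_1$. The inverse map is given by
\[t_1=\alpha h-Qu,\qquad t_2=\beta h+Pu,\qquad t_0=h^{-1}[w-t_1P^\sharp-t_2Q^\sharp,w].\]
The second of these formulas proves the last claim.
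\end{proof}

Consider the shear $(v,w,u)\mapsto(v+\sigma w,w,u)$, $\sigma\in\C$. It commutes with $\Gamma$ and fixes $h$. Its generator is a locally nilpotent derivation $\partial$ of $\C[v,t,h^{-1}]$, and $h^m\partial$ preserves $\C[v,t]$ for some $m$. With one more variable $c$, we obtain an automorphism $\Theta=\exp(ch^m\partial)$ of $(V/\Gamma)\times\A^4$. It is given by
\begin{equation}
\label{eq:Theta}
\Theta:(v,w,u,c)\mapsto(v+ch^mw,\,w,\,u,\,c).
\end{equation}

\subsection{Cylinders over icosahedral surfaces}
\label{sec:icocharts}
Let $X$ be icosahedral, let $U=V/\Gamma$, and fix a component $D_i$. We first put the chart in a normal form. Every nonzero invariant form is a unit of $\KK$, because its zero set in $U$ is a union of rays and these are closed in $X$.

The covering $V\to U$ is \'etale away from the origin, and $\A^1$ is simply connected. By Abhyankar's lemma, the chart is therefore evaluation at a vector $v$ with coordinates in $\KK[x^{1/120}]$. Monodromy around $x=0$ sends $v$ to $\gamma v$ for some $\gamma\in\Gamma$. Every nonzero linear form in $v$ divides an invariant form, so it is a unit of $\KK[x^{1/120}]$. The vector $v$ has a pole, of rational order $a>0$ say, since $D_i$ has no centre on $U$.

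Choose an eigenbasis $f_1,f_2$ of $\gamma$ with $[f_1,f_2]=1$, such that the first coordinate of $v$ has a pole of order $a$. After a change of $x$, this coordinate equals $x^{-a}$. As $\det\gamma=1$, the second coordinate is $x^az$ with $z\in\KK$. The area form $\omega$ of $V$ descends to a nowhere vanishing form on $U_\reg$, and
\[\omega=-ax^{-1}\,(\partial z/\partial y)\,dx\wedge dy.\]
So we can change $y$ as in Section \ref{sec:ruled}, and obtain
\begin{equation}
\label{eq:icochart}
v=\epsilon_1+z\epsilon_2,\qquad \epsilon_1=x^{-a}f_1,\quad\epsilon_2=x^af_2,\qquad z=\phi(x)+x^ky.
\end{equation}
Here $\phi$ is a Laurent polynomial and $k-1$ is the order of $\omega$ along $D_i$. The \emph{type} of $D_i$ consists of $a$, $k$ and the conjugacy class of $\gamma$.

Two components of the same type have charts \eqref{eq:icochart} with the same basis $f_1,f_2$. Indeed, for $\gamma\ne\pm1$ the eigenline containing $f_1$ is determined by $a$, and for $\gamma=\pm1$ a general basis serves both.

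\begin{Proposition}
\label{prop:ico}
Let $X,X'\supset U$ be icosahedral surfaces. Suppose that the components of $X\setminus U$ and $X'\setminus U$ can be matched so that their types agree. Then $X\times\A^4\cong X'\times\A^4$.
\end{Proposition}
\begin{proof}
Matching charts differ by $v\mapsto v+\theta\epsilon_2$, where $\theta=\phi'-\phi$. We store approximations of $\epsilon_2$ and $\theta$ in the variables $w$ and $c$, and then apply $\Theta$. The index $i$ is suppressed.

Write $w=w_1\epsilon_1+w_2\epsilon_2$. By equivariance, $P^\sharp(v)$ and $Q^\sharp(v)$ lie in $\KK\epsilon_1+\KK\epsilon_2$. The map $t\mapsto(w_1,w_2,t_2/P(v))$ is thus $\KK$-linear, with a matrix of the form
\[\begin{pmatrix}1&*&*\\z&*&*\\0&0&P(v)^{-1}\end{pmatrix}.\]
The upper left block has determinant $[v,P^\sharp]=P(v)$, which is a unit. So the matrix has determinant one and is a product of diagonal and unitriangular matrices. For a large integer $\ell$, extend the chart to $\iota:\OO(U)[t,c]\to\KK_4$ by
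\begin{equation}
\label{eq:tube}
(w_1,\;w_2-1,\;c-\theta(x),\;t_2/P(v))=(x^\ell\tau_1,\;x^\ell\tau_2,\;x^\ell\tau_3,\;x^{-3\ell}\tau_4).
\end{equation}
Lemma \ref{lem:frame} applies to these maps.

We compute the image of this point under $\Theta$. Let $O_j$ denote any element of $x^{j\ell-b}\RR_4$, where $b$ is independent of $\ell$. We have $h=w_2-zw_1=1+O_1$, and so $\sigma:=ch^m=\theta+O_1$. Put
\[\mu=1+\sigma w_1=1+\theta w_1+O_2,\qquad x'=x\mu^{-1/a}.\]
The basis belonging to $x'$ is $\epsilon_1'=\mu\epsilon_1$, $\epsilon_2'=\mu^{-1}\epsilon_2$. Therefore
\[v':=v+\sigma w=\epsilon_1'+\mu(z+\sigma w_2)\epsilon_2'=\epsilon_1'+\bigl(\phi'(x')+x'^ky'\bigr)\epsilon_2',\]
where $y'=y+O_1$. This is the chart of $X'$ in the variables $x',y'$.

The coordinates of $w$ in the new basis are $w_1'=w_1/\mu$ and $w_2'=\mu w_2$. With $\dot\theta=d\theta/dx$ we find
\begin{align*}
w_1'&=x'^\ell\tau_1+O_2,\\
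w_2'-1&=x'^\ell\bigl(\tau_2+\theta(x')\tau_1\bigr)+O_2,\\
c-\theta(x')&=x'^\ell\bigl(\tau_3+a^{-1}x'\theta(x')\dot\theta(x')\tau_1\bigr)+O_2.
\end{align*}
The errors disappear when $\tau_1,\tau_2,\tau_3$ are replaced by suitable $\tau_j'=\tau_j+O_1$.

It remains to consider the new value $t_2'$ of $t_2$. The map $\Theta$ fixes $u$, and $h$, $P(v)$ and $P(v')$ are units whose orders do not depend on $\ell$. Lemma \ref{lem:intertwiner} then gives
\[t_2'/P(v')=t_2/P(v)+O_0=x'^{-3\ell}\tau_4',\qquad\tau_4'=\tau_4+O_1.\]

For large $\ell$, the substitution $\psi:(x,y,\tau)\mapsto(x',y',\tau')$ is congruent to the identity modulo $x^2$. It is therefore an automorphism of $\RR_4$. We have shown that $\iota\circ\Theta^*=\psi\circ\iota'$, where $\iota'$ is defined for $X'$ as in \eqref{eq:tube}, apart from an extra unitriangular factor. Lemma \ref{lem:frame} applies to the maps $\iota'$ as well. Hence $\Theta^*$ maps a polynomial ring in four variables over $\OO(X')$ onto such a ring over $\OO(X)$.
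\end{proof}

\section{The classification}
\label{sec:classification}

We now deform $X$ within the hypotheses of Propositions \ref{prop:ruled} and \ref{prop:ico}. In a family of pairs $(S_\lambda,B_\lambda)$, an ample divisor supported on the boundary remains ample for nearby $\lambda$. So $X_\lambda=S_\lambda\setminus B_\lambda$ is affine for $\lambda$ in a nonempty open set, and only such $\lambda$ are considered.

\subsection{Regluing along a fibre}
Let $X$ be ruled, with the notation of Section \ref{sec:ruled}. Let $\Lambda$ be the invertible sheaf on $C$ of rational functions $\beta$ such that the vector field $\beta\,\partial/\partial z$ is regular on $X$. At $p\notin Z$ this means that $e_i\,\mathrm{ord}_p\beta\ge k_i$ for all $D_i$ over $p$. Up to isomorphism, $\Lambda$ depends only on $\pi$. If $\delta=0$, then $X$ is a torsor under $\Lambda$. Its class $\xi\in H^1(C,\Lambda)$ is nonzero, because $X$ contains no complete curve.

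We claim that $\deg\Lambda<0$. Let $f\in\OO(X)$ have degree $j$ in $z$. Applying $(\beta\,\partial/\partial z)^j$ to $f$ shows that its leading coefficient is a section of $\Lambda^{-j}$. If $\deg\Lambda\ge0$, the functions of degree at most $j$ would span a space of dimension at most $j+1$. This is impossible for all $j$, since $\OO(X)$ contains two algebraically independent functions. Hence
\begin{equation}
\label{eq:h1}
h^1(C,\Lambda)=g-1-\deg\Lambda\ge g.
\end{equation}

\begin{Proposition}
\label{prop:reglue}
Suppose that $g\ge1$ or $\delta\ge3$, and that $(g,\delta,\deg\Lambda)\ne(1,0,-1)$. Then $X\times\A^2\cong X'\times\A^2$ for some $X'\not\cong X$.
\end{Proposition}
\begin{proof}
Let $(S,B)$ be relatively minimal. Shrink $Z$ so that $S$ restricts to $Z\times\PP^1$ and $C\setminus Z$ has at least two points. Choose $p\in C\setminus Z$, with degenerate fibre if $\delta>0$. Cut $S$ into its parts over the affine curves $Z\cup\{p\}$ and $C\setminus\{p\}$. Reglue them over $Z$ by
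\[z\mapsto\lambda z\quad\text{if }\delta\ge2,\qquad z\mapsto z+\lambda\beta_0\quad\text{if }\delta\le1.\]
In the second case $g\ge1$, and by \eqref{eq:h1} we can choose $\beta_0\in\OO(Z)$ with nonzero \v Cech class in $H^1(C,\Lambda)$. If $\delta=0$, then $h^1(C,\Lambda)\ge2$, and we choose this class independent of $\xi$.

The resulting surfaces $X_\lambda$ have the same $p_i,e_i,k_i$ as $X$. Only the $\phi_i$ over $p$ change, to $\lambda\phi_i$ or $\phi_i+\lambda\beta_0$. By Proposition \ref{prop:ruled}, $X_\lambda\times\A^2\cong X\times\A^2$. Suppose that all $X_\lambda$ are isomorphic to $X$.

We first show that uncountably many $X_\lambda$ are isomorphic over $C$. If $g\ge1$, every isomorphism respects the fibrations. It induces an automorphism of $C$ preserving the class of $\Lambda$, and there are only finitely many of these. If $g=0$, then $H$ has at least three neighbours, so the pairs $(S_\lambda,B_\lambda)$ are admissible. By Lemma \ref{lem:countable} and the countability of their Picard groups, the fibrations of the $X_\lambda$ give only countably many pencils on $X$. Finally, only finitely many automorphisms of $\PP^1$ preserve a set of $\delta\ge3$ points.

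An isomorphism $X_\lambda\to X_{\lambda'}$ over $C$ has the form $z\mapsto\alpha z+\beta$ with $\beta\in\OO(Z)$. The function $\alpha$ is constant, since multiplication by $\alpha$ preserves $\Lambda$. For $\delta=0$ the classes of the two torsors are then proportional, which forces $\lambda=\lambda'$.

Let $\delta>0$. To each $D_i$ and each $e_i$-th root of unity $\zeta$ we attach the disc of Puiseux series
\[z\equiv\phi_i(\zeta s^{1/e_i})\pmod{s^{k_i/e_i}}.\]
It consists of the arcs that converge to a point of $D_i$, with $x=\zeta s^{1/e_i}$. The discs over a point of $C$ are therefore disjoint, and there are at least two of them if the fibre is degenerate. Isomorphisms over $C$ map discs to discs. So we can find $\lambda\ne\lambda'$ and an isomorphism that preserves all labels $(i,\zeta)$.

The difference of two disjoint discs has a well-defined leading term, which the isomorphism multiplies by $\alpha$. If $\delta\ge2$, a degenerate fibre other than the one over $p$ gives $\alpha=1$. The fibre over $p$ then gives $\lambda=\lambda'$. If $\delta=1$, the fibre over $p$ gives $\alpha=1$. Then $\beta$ is a section of $\Lambda$ away from $p$, and $\beta-(\lambda'-\lambda)\beta_0$ is a section of $\Lambda$ at $p$. So $(\lambda'-\lambda)\beta_0$ is a coboundary, and again $\lambda=\lambda'$. In all cases we have a contradiction.
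\end{proof}

\subsection{Counting centres}
Consider a morphism \eqref{eq:presentation} satisfying $(*)$, where $X$ is icosahedral or ruled with $g=0$. Let $r$ be the number of outer blow-ups. Let each outer centre vary on its component, away from the nodes. This gives a family $(S_\lambda,B_\lambda)$ over an irreducible variety $T$ of dimension $r$. All $X_\lambda$ contain $U=S_0\setminus B_0$.

\begin{Lemma}
\label{lem:count}
Suppose that $(S,B)$ is obtained from an admissible completion by inner blow-ups, and that $r>\dim\Aut(S_0,B_0)$. Then $X_\lambda\not\cong X$ for some $\lambda$ with $X_\lambda$ affine.
\end{Lemma}
\begin{proof}
The first hypothesis depends only on the weighted dual graph, so it holds for all $(S_\lambda,B_\lambda)$. Suppose that all affine $X_\lambda$ are isomorphic to $X$. By Lemma \ref{lem:countable}, the corresponding pairs fall into countably many isomorphism classes. Each pair contains only countably many negative curves.

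If an isomorphism between two pairs matches their exceptional curves in order, it descends to an automorphism of $(S_0,B_0)$. So a nonempty open subset of $T$ is covered by countably many orbits of the identity component of $\Aut(S_0,B_0)$. These orbits have dimension less than $\dim T$, which is impossible over $\C$.
\end{proof}

\begin{Proposition}
\label{prop:icofails}
Let $X$ be icosahedral with $X\ne V/\Gamma$. Then $X\times\A^4\cong X'\times\A^4$ for some $X'\not\cong X$.
\end{Proposition}
\begin{proof}
The types of the $D_i$ are constant on $T$. Indeed, the monodromy class is locally constant. The numbers $a$ and $k$ are determined by the multiplicities of $\bar D_i$ in the pullback of $L\subset\bar U$ and in the divisor of $\omega$. These depend only on the combinatorics of the blow-ups. So Proposition \ref{prop:ico} applies to all $X_\lambda$.

An automorphism of $(S_0,B_0)$ lifts to an automorphism of $V$ that fixes the origin and preserves degrees of polynomials. The lift is thus linear, and it normalises $\Gamma$. Hence $\dim\Aut(S_0,B_0)=1$, and by Lemma \ref{lem:count} it suffices to prove $r\ge2$.

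By $(*)$, the last blow-up creates one of the tips $\bar D_i$, so it is outer. Suppose that all earlier blow-ups are inner. The divisors on $B_0$ that are dual to its components under the intersection form are
\begin{align*}
L^*&=30L+15L_2+10L_3+6L_5,& L_2^*&=15L+7L_2+5L_3+3L_5,\\
L_3^*&=10L+5L_2+3L_3+2L_5,& L_5^*&=6L+3L_2+2L_3+L_5.
\end{align*}
All coefficients are positive integers. This property survives an inner blow-up at $G_1\cap G_2$ with exceptional curve $G$. The old dual divisors pull back, and the new one is the pullback of $G_1^*+G_2^*$ minus $G$.

Let the last centre lie on the component $G$. The pullback of $G^*$ minus $\bar D_i$ is then effective, nonzero, and orthogonal to every component of $B$. This is impossible, since $B$ supports an ample divisor.
\end{proof}

\subsection{Fibrations over the projective line}
In this subsection $X$ is ruled with $g=0$, and has no $\A^1$-fibration over an affine curve. By Lemma \ref{lem:zero}, contracting $(-1)$-curves with at most two neighbours in the boundary always ends in an admissible completion. An outer contraction along the way would prevent the use of Lemma \ref{lem:count}. We avoid it by changing the fibration.

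\begin{Lemma}
\label{lem:choice}
The surface $X$ has an $\A^1$-fibration with a relatively minimal completion that is obtained from an admissible completion by inner blow-ups.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:countable}, the numbers $d(S,B)$ are bounded above. Choose a fibration and a relatively minimal completion for which $d(S,B)$ is maximal, and contract $B$ to an admissible boundary. Suppose that an outer contraction occurs. Stop after the first one, at $(S',B')$, so that $d(S',B')=d(S,B)+1$.

The first curve contracted is $H$, and each later one meets the image of the earlier ones. So the contracted curves form a twig $\Xi$ containing $H$. This twig is attached to a component $G$ of a singular fibre. The rest of $B$ lies beyond $G$ in that fibre, as seen from the root. If $B'=G$, then $G$ has positive self-intersection on $S'$, which Lemma \ref{lem:zero} excludes. So $G$ has a neighbour $G'$ in $B'$.

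We need an observation on singular fibres: at most one of the branches beyond a given component is free of $(-1)$-curves. To see this, rebuild the fibre from its root. When the component appears, there is at most one branch beyond it. Any branch added later contains a $(-1)$-curve, namely its most recent member. By repeated use of the observation, a branch free of $(-1)$-curves is a chain attached at one of its ends.

Now contract $(-1)$-curves of the fibre that lie beyond $G$, other than $G'$, as long as possible. This does not affect $\Xi$. By the observation, $G$ and the remaining curves beyond it form a chain. Contracting $\Xi$ as well gives a morphism $S'\to S_1$, under which the image $B_1$ of $B'$ is a chain with at least two components. The surface $X_1=S_1\setminus B_1$ is the complement of some curves in $X$, so it is affine.

Contract $(-1)$-curves of $B_1$ as long as at least three components remain. The resulting chain is not negative semidefinite, so it contains a curve of nonnegative self-intersection. Lemma \ref{lem:zero} gives an $\A^1$-fibration of $X_1$ whose section at infinity $H'$ is inner for $(S_1,B_1)$. The components of $B_1$ come from the connected curve $B'$, so $H'$ is also inner for $(S',B')$.

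Take an inner blow-up of $(S',B')$ whose boundary contains $H'$. The general fibres of the new fibration end in distinct points of $H'$. The fibration therefore has no base point on this surface, and it extends to an $\A^1$-fibration of $X$. Passing to a relatively minimal completion does not decrease $d$. This contradicts the maximality of $d(S,B)$.
\end{proof}

\begin{Proposition}
\label{prop:rational}
We have $X\times\A^2\cong X'\times\A^2$ for some $X'\not\cong X$.
\end{Proposition}
\begin{proof}
Take the fibration and the completion $(S,B)$ of Lemma \ref{lem:choice}. The tips of $B$ have self-intersection at most $-2$, and $B$ is not a chain, since an admissible chain is negative definite. In particular $\delta\ge1$. By Proposition \ref{prop:reglue} we may assume $\delta\le2$.

Then $U=S_0\setminus B_0$ is $Z\times\A^1$ with $Z=\A^1$ or $Z=\A^1\setminus\{0\}$. The numbers $e_i$ and $k_i$ are determined by the combinatorics of the blow-ups, so Proposition \ref{prop:ruled} applies to the family over $T$. Put $n=-H^2$. Counting translations along the fibres, scalings and automorphisms of the base gives
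\[\dim\Aut(S_0,B_0)\le\max(n+1,0)+1+(3-\delta).\]
By Lemma \ref{lem:count}, it suffices to show that $r$ exceeds this number.

Suppose that $n\le1$. Then $H$ is not a tip, so $\delta=2$ and the bound is at most $4$. In each singular fibre the first blow-up is outer, and by $(*)$ so is the last. They are distinct, because the root is not a $(-1)$-curve. If a fibre has no other outer blow-up, then it is a chain starting at the root until the last blow-up is made. As $B$ is not a chain, this does not happen in both fibres. Hence $r\ge5$.

Suppose that $n\ge2$, so that the bound is $n+5-\delta$. We have $d(S_0,B_0)=n+6-2\delta$. Obtain $B^+$ from $\tilde B$ by deleting one $(-1)$-curve $\bar D_i$ from each singular fibre. Then $B^+$ is a tree of rational curves, and with $K=K_S$,
\[K\cdot(K+B^+)=n+6-\delta-r.\]
Since $B^+\cdot(K+B^+)=-2$, the Riemann--Roch formula shows that this number equals $\chi(2K+B^+)$.

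The divisor $2K+B^+$ has degree $-3$ on a general fibre, so it has no sections. All components of $B$ have self-intersection at most $-2$, so $K\cdot A\ge0$ for an effective ample divisor $A$ supported on $B$. This gives
\[h^2(2K+B^+)=h^0(-K-B^+)=0.\]
Therefore $\chi(2K+B^+)\le0$, that is, $r\ge n+6-\delta$.
\end{proof}

\subsection{The cancellative cases}
We can now finish the classification.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Cases (i) and (ii) are cancellative by \ref{IF} and \ref{FKZ}.

For (iii), the sum map makes $\mathrm{Sym}^2E$ a $\PP^1$-bundle over $E$, and $X$ is the complement of a section of self-intersection $1$. So $X$ is ruled with $(g,\delta,\deg\Lambda)=(1,0,-1)$. It is the only such surface over $E$. Indeed, all line bundles of degree $-1$ on $E$ are translates of each other, and $h^1(E,\Lambda)=1$.

Suppose that $X'\times\A^n\cong X\times\A^n$. The map from this cylinder to $E$ factors through $X'$. Each fibre of $X'\to E$ becomes $\A^{n+1}$ after multiplication by $\A^n$, so it is an affine line \cite{AEH}. Thus $X'$ is ruled over $E$ with $\delta=0$. The relative canonical sheaf of the cylinder over $E$ is the pullback of both $\Lambda^{-1}$ and $\Lambda'^{-1}$. Pullback along an affine space bundle is injective on Picard groups, so $\Lambda'\cong\Lambda$. Hence $X'\cong X$.

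For (iv), suppose that $X'\times\A^n\cong(V/\Gamma)\times\A^n$. Then $X'$ is factorial and singular, and $\bar\kappa(X'_\reg)=-\infty$. By Lemma \ref{lem:icosahedral}, it contains $V/\Gamma$. An equation for a component of the complement would be a nonconstant unit on $V/\Gamma$, and there is none. So $X'\cong V/\Gamma$.

Now suppose that none of (i)--(iv) holds. If $X$ is singular, we apply Lemma \ref{lem:icosahedral} and Proposition \ref{prop:icofails}. If $X$ is smooth, it has an $\A^1$-fibration \cite{Fu,MS}. If there is one over an affine curve, we apply \ref{FKZ}. Otherwise $X$ is ruled, and we apply Proposition \ref{prop:reglue} for $g\ge1$ and Proposition \ref{prop:rational} for $g=0$.
\end{proof}

\section{Examples and applications}
\label{sec:examples}

The first consequence is that cancellation for smooth surfaces is decided by two variables. One variable does not suffice, by the examples of \cite{Du2}.

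\begin{Corollary}
Let $X$ be a smooth affine surface such that $X\times\A^2\cong X'\times\A^2$ implies $X\cong X'$. Then $X$ is cancellative.
\end{Corollary}

\begin{Example}[Ruled surfaces over an elliptic curve]
Let $X$ be the complement of an ample section $H$ in a $\PP^1$-bundle over an elliptic curve. Then $\bar\kappa(X)=-\infty$ and $\deg\Lambda=-H^2$. The surface is not a line bundle over a curve, since all its affine lines are fibres over a complete curve. It is cancellative exactly when $H^2=1$. That case is the counterexample to the conjecture of \cite{Du2}.
\end{Example}

\begin{Example}[An icosahedral surface that is not cancellative]
Start from the pair \eqref{eq:fork} and make $32$ outer blow-ups, the first on $L$ and each later one on the preceding exceptional curve. Let $\bar D$ be the last exceptional curve, and let $B=\tilde B-\bar D$. Write $E_j$ for the total transforms of the exceptional curves.

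The orthogonal complement of $B$ in the Picard group is generated by $L^*-E_1-\dots-E_{32}$, which has square $-2$. So $B$ is not negative semidefinite. A curve disjoint from $B$ would pass through the last centre on the preceding surface. Its class there would be a multiple of $L^*-E_1-\dots-E_{31}$, which has square $-1$. There is at most one such curve, and we choose the last centre away from it.

Then $B$ meets every curve, and $X=S\setminus B$ is affine \cite{Go}. It is the union of $V/\Gamma$ and an affine line. It has no $\A^1$-fibration by Lemma \ref{lem:icosahedral}, and it is not cancellative by Proposition \ref{prop:icofails}.
\end{Example}

\section{Discussion and further research directions}
\label{sec:discussion}

Theorem \ref{thm:main} does not cover all normal surfaces. Local factoriality was used to exclude cyclic quotient singularities and to single out the icosahedral group. For other groups, the dual divisors in the proof of Proposition \ref{prop:icofails} need not be integral, and that proof no longer shows that $X$ has moduli. There may be further cancellative surfaces among those that contain $V/G$ and one more curve.

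We do not know whether four variables are needed in the singular case. The intertwiner uses three of them, and the fourth records the size of the shear.

Finally, Propositions \ref{prop:ruled} and \ref{prop:ico} give only sufficient conditions for two cylinders to be isomorphic. It would be interesting to determine, for a surface that is not cancellative, all surfaces that share its cylinders.

\end{document}
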